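\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\BA}{\mathbf{A}}
\newcommand{\BC}{\mathbf{C}}
\newcommand{\BE}{\mathbf{E}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\BQ}{\mathbf{Q}}
\newcommand{\BT}{\mathbf{T}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CY}{\mathcal{Y}}
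\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{Mod $\ell$ representations of arithmetic fundamental groups\\
{\small (A short proof of de Jong's conjecture)}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth curve over a finite field of characteristic $p$, and let $\BF$ be a finite field of characteristic $\ell\neq p$. We give a short proof of de Jong's conjecture that continuous representations of $\pi_1(X)$ over $\BF[[x]]$ have finite geometric monodromy. Hence the deformation ring, with fixed determinant of finite order, of any absolutely irreducible mod $\ell$ representation is finite over $\BZ_\ell$. This contains the theorem of B\"ockle and Khare, and it includes the prime $\ell=2$, which Gaitsgory's theorem omits. The proof uses Lafforgue's theorem, but neither Taylor--Wiles systems nor geometric Langlands theory.
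\end{abstract}

\tableofcontents

\section{Introduction}

Fix a finite field $k$ with $q$ elements and of characteristic $p$, and a smooth, geometrically irreducible curve $X$ over $k$. We write $K$ for its function field, $S$ for the set of places of $K$ missing from $X$, and $\overline X$ for $X\times_k\overline k$. The group $\pi_1(\overline X)$ is normal in $\pi_1(X)$, with quotient $\widehat\BZ$. Let $\BF$ be a finite field of characteristic $\ell\neq p$. Our subject is the following statement.

\begin{conj}[de Jong \cite{dejong}]\label{conj}
For every continuous $\rho:\pi_1(X)\to\GL_n(\BF[[x]])$, the group $\rho(\pi_1(\overline X))$ is finite.
\end{conj}

Its interest comes from deformation theory. Let $\rhobar:\pi_1(X)\to\GL_n(\BF)$ be continuous and absolutely irreducible. Let $\CO$ be the ring of integers of a finite extension of $\BQ_\ell$; enlarging $\BF$, we take its residue field to be $\BF$. Given a lift $\eta:\pi_1(X)\to\CO^*$ of $\det\rhobar$ of finite order, let $R_X^\eta$ be the universal ring for deformations of $\rhobar$ to $\CO$-algebras with determinant $\eta$, as in \cite{mazur}. De Jong proved his conjecture for $n\le2$, and showed that it governs the finiteness of $R_X^\eta$ over $\BZ_\ell$.

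\subsection{Results}

\begin{theorem}\label{main}
Conjecture~\ref{conj} holds for all $n$ and all $\ell\neq p$.
\end{theorem}

\begin{theorem}\label{rings}
For every absolutely irreducible $\rhobar$, the ring $R_X^\eta$ is finite over $\BZ_\ell$. If $S\ne\emptyset$, it is also flat over $\BZ_\ell$ and a complete intersection.
\end{theorem}

The main theorem of B\"ockle and Khare is a special case.

\begin{cor}\label{corBK}
Suppose that $\rhobar$ is absolutely irreducible on a decomposition group at some $v\in S$. Then $R_X^\eta$ is finite flat over $\BZ_\ell$, and Conjecture~\ref{conj} holds for every $\rho$ that reduces to $\rhobar$.
\end{cor}

\begin{remark}
Corollary~\ref{corBK} contains Theorems 1.6, 3.1 and 4.1 of \cite{bk}. Each of these assumes in addition that $\rhobar$ is tame at $v$ and that its image is large. In the first, for example, the image is $\SL_n(\BF)$, with $\ell\nmid n$, $|\BF|\ge4$, and $|\BF|>5$ if $n=2$.
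\end{remark}

\subsection{On the proof, its ingredients and earlier work}

\noindent{\bf On the proof of Theorem~\ref{main}:}
A counterexample would yield an irreducible $\rho$ with infinite geometric monodromy on a projective curve, of genus $g$ say. Its Frobenius eigenvalues define Hecke operators $H_d$, $d\geq0$. They act on functions of pairs $(\CQ,\beta)$, where $\CQ$ is a vector bundle of rank $r$ and $\beta:\CQ\to\CO_D$ is a map to the structure sheaf of an effective divisor. We prove two incompatible statements.

The first is that $H_d=0$ for $d>n(r(2g-2)+\deg D)$ (Theorem~\ref{vanishing}). On an eigenform with Galois representation $\sigma$, the series $\sum H_dt^d$ is essentially the $L$-function of $\rho\otimes\overline\sigma$. This is a polynomial, because $\overline\sigma$ has finite geometric monodromy and $\rho$ does not. Eigenforms need not span the mod $\ell$ automorphic forms, so the argument has to be made over the Hecke algebra. We do this by lifting the $L$-function to characteristic zero, which only requires lifting an endomorphism of a projective module. The representation $\rho$ is never lifted.

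The second is that the $H_d$ cannot all vanish in this range (Proposition~\ref{raising}). The proof uses only Serre duality, Riemann--Roch and the finite Fourier transform.

\bigskip

\noindent{\bf Remarks on the ingredients:}
The one deep input is Lafforgue's construction of the Galois representations attached to cusp forms \cite{lafforgue}, on which \cite{bk} also rests. Besides this we use Harder's finiteness theorem, the local functional equation of Godement and Jacquet, the Grothendieck--Ogg--Shafarevich formula, and Grothendieck's trace formula in the noncommutative form proved by Witte. No result of \cite{bk} or \cite{gaitsgory} is used.

\bigskip

\noindent{\bf Comparison with earlier work:}
The proof in \cite{bk} lifts $\rhobar$ to characteristic zero, transfers to a division algebra, lowers the level after base change, and then patches Taylor--Wiles systems. None of these steps occurs here, which is why the hypotheses on $\rhobar$ disappear.

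Gaitsgory \cite{gaitsgory} proves the conjecture for $\ell>2$ by carrying the proof of the geometric Langlands conjecture for $\GL_n$ over to $\BF((x))$-coefficients. His method does not need Lafforgue's theorem, and it yields Hecke eigensheaves, which ours does not. We work with functions only, and we never construct an eigenform for $\rho$. In particular we need no converse theorem and no root numbers for $\rho$. The restriction $\ell>2$ persists in recent applications (see the introduction of \cite{luoxu}), and we know of no earlier proof for $\ell=2$ and general $\rho$.

Several ideas are borrowed. The $H_d$ are the function-theoretic form of the averaging functors that Frenkel, Gaitsgory and Vilonen \cite{fgv} build from Laumon's sheaf \cite{laumon}. They deduce an $\ell$-adic vanishing theorem, for $D=0$ and $r<n$, from Lafforgue's work, and this is the model for Theorem~\ref{vanishing}. The alternation of Fourier transforms and extensions in Proposition~\ref{raising} is the construction of Shalika and Piatetski-Shapiro, in the form given in \cite{laumon}. Its first step is Dirichlet approximation as used in the circle method. Lemma~\ref{traces} is the usual argument for rings of traces, cf.\ \cite{carayol}, and Lemma~\ref{dets} is a version of Amitsur's formula \cite{amitsur}. The reductions in Section~\ref{final} are de Jong's. To our knowledge Propositions~\ref{lift} and~\ref{raising} are new.

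\section{Galois cohomology}\label{galois}

In this section and the next we work under the following assumption, which will turn out to be contradictory.

\begin{assumption}\label{ass}
The curve $X$ is projective of genus $g$. The continuous representation $\rho:\pi_1(X)\to\GL_n(\BF[[x]])$ is irreducible over $\BF((x))$, and $\rho(\pi_1(\overline X))$ is infinite.
\end{assumption}

Let $\BE$ be an algebraic closure of $\BF((x))$, and let $V=\BE^n$ be the space of $\rho$. Let $W$ be the ring of Witt vectors of $\BE$, so that $W/\ell=\BE$. It has the cardinality of the continuum, and we fix an embedding $W\subset\BC$. We take $\overline\BQ_\ell$ inside $\BC$. For a place $v$, let $q_v=q^{\deg v}$, let $I_v$ be an inertia group and $F_v$ a geometric Frobenius element. Let $\alpha_{v,1},\dots,\alpha_{v,n}\in\BE^*$ be the eigenvalues of $\rho(F_v)$, and choose lifts $a_{v,i}\in W$ of them.

\begin{lemma}\label{noinv}
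No open subgroup of $\pi_1(\overline X)$ has nonzero invariants or coinvariants on $V$.
\end{lemma}

\begin{proof}
The vectors of $\BF((x))^n$ with open stabilizer in $\pi_1(\overline X)$ form a $\pi_1(X)$-stable subspace. It is proper because $\rho(\pi_1(\overline X))$ is infinite, so it is zero. The same applies to the dual, and invariants commute with extension of scalars.
\end{proof}

\subsection{Families of $\ell$-adic representations}\label{families}

Fix $r\ge1$ and a finite set $\Sigma$ of places, and put $U=X\setminus\Sigma$. Let $\Gamma\subset\pi_1(U)$ be the Weil group. Its degree map $\deg:\Gamma\to\BZ$ has kernel $\Gamma_0=\pi_1(\overline U)$, and $\deg F_v=\deg v$.

Let $O\subset\overline\BQ_\ell$ be the ring of integers of a finite extension of $\BQ_\ell$. Suppose we are given finitely many tuples $(\sigma_1,\dots,\sigma_m)$, of varying lengths, of continuous representations $\sigma_j:\pi_1(U)\to\GL_{r_j}(O)$ with $\sum r_j=r$. Put
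\[
B=\prod_{\text{tuples}}O[z_1^{\pm1},\dots,z_m^{\pm1}],
\]
and define $\sigma:\Gamma\to\GL_r(B)$ on each factor by $\sigma(\gamma)=\bigoplus_j z_j^{\deg\gamma}\sigma_j(\gamma)$. Let $\BT\subset B$ be the $\BZ_\ell$-algebra generated by $\det\sigma(F_v)^{-1}$ and the coefficients of $\det(1-t\sigma(F_v))$, for $v\notin\Sigma$. Unmarked tensor products of $\BZ_\ell$-algebras are over $\BZ_\ell$.

A \emph{specialization} $s$ is a choice of one tuple and of values $z_j\in\BC^*$. It gives a homomorphism $s:W\otimes B\to\BC$ and a representation $\sigma_s$ of $\Gamma$ on $\BC^r$. The local factor and the conductor exponent of $\sigma_s$ at $v$ are
\[
L_v(\sigma_s,t)=\det(1-tF_v\mid\sigma_s^{I_v})^{-1},\qquad
c_v(\sigma_s)=r-\dim\sigma_s^{I_v}+\sum_j\Sw_v(\sigma_j).
\]
The aim of this section is the following result.

\begin{prop}\label{lift}
There is a polynomial $\CL\in(W\otimes\BT)[t]$ with the following properties.
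\begin{enumerate}
\item[(i)] Modulo $\ell(W\otimes\BT)[[t]]$, it is congruent to
\[
\prod_{v\notin\Sigma}\prod_{i=1}^n\det\bigl(1-a_{v,i}t^{\deg v}\sigma(F_v)\bigr)^{-1}.
\]
\item[(ii)] For every specialization $s$, the product
\[
s(\CL)\prod_{v\in\Sigma}\prod_{i=1}^nL_v(\sigma_s,a_{v,i}t^{\deg v})
\]
is a polynomial of degree at most $n\bigl(r(2g-2)+\sum_{v\in\Sigma}c_v(\sigma_s)\deg v\bigr)$.
\end{enumerate}
\end{prop}

\subsection{On traces and determinants}

Let $\BT'\supset\BT$ be the $\BZ_\ell$-algebra generated by the coefficients of $\det(1-t\sigma(\gamma))$ for all $\gamma\in\Gamma$. We will use that a homomorphism from $\Gamma$ to a finite group extends continuously to $\pi_1(U)$ if it is continuous on $\Gamma_0$.

\begin{lemma}\label{traces}
The $\BZ_\ell$-algebra $\BT$ is finitely generated, $B$ is a finite $\BT$-module, and there is $u\in1+\ell\BT$ with $u\BT'\subset\BT$.
\end{lemma}

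\begin{proof}
Fix $v\notin\Sigma$. An eigenvalue of $\sigma_j(F_v)$ is an $\ell$-adic unit, and its product with $z_j^{\deg v}$ is an eigenvalue of $\sigma(F_v)$. The eigenvalues of $\sigma(F_v)^{\pm1}$ are integral over $\BT$, hence so are the $z_j^{\pm1}$. Thus $B$ is finite over $\BT$, and $\BT$ is finitely generated by the Artin--Tate lemma.

Let $\mathfrak m\ni\ell$ be a maximal ideal of $\BT$. For every $j$ the ring $B/\mathfrak m^jB$ is finite, so Chebotarev's theorem, applied to $\sigma$ over this ring, gives $\BT'\subset\BT+\mathfrak m^jB$. Krull's intersection theorem for $(B/\BT)_{\mathfrak m}$ now shows $(\BT'/\BT)_{\mathfrak m}=0$. Therefore $\ell$ and the annihilator of the finite module $\BT'/\BT$ generate the unit ideal.
\end{proof}

Let $\Lambda\subset M_r(B)$ be the $\BT'$-span of $\sigma(\Gamma)$. It is a finite $\BT'$-algebra. Put
\[
A=W\otimes\BT',\qquad R=W\otimes\Lambda\subset M_r(W\otimes B).
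\]
A matrix $M$ of size $\nu$ over $R[[t]]$ is a matrix of size $\nu r$ over $(W\otimes B)[[t]]$, and $\det M$ is taken in this sense.

\begin{lemma}\label{dets}
Let $J$ be an ideal of $\BT'$, possibly the unit ideal.
\begin{enumerate}
\item[(i)] If $M\in1+tM_\nu(JR)[[t]]$, then $\det M\in1+tJA[[t]]$.
\item[(ii)] For each $j\geq1$ there is a homomorphism
\[
\delta:K_1\bigl((R/JR)[t]/t^j\bigr)\longrightarrow\bigl((A/JA)[t]/t^j\bigr)^*
\]
that sends the class of any $M\in1+tM_\nu(R)[[t]]$ to $\det M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The group $JR$ is generated by the elements $a\sigma(\gamma)$ with $a\in JA$. By removing terms of lowest order in $t$ one at a time, we write $M$ as a $t$-adically convergent product of matrices $1-at^i\sigma(\gamma)e_{bc}$, where $i\geq1$ and $e_{bc}$ is a matrix unit. Such a factor has determinant $1$ if $b\neq c$, and $\det(1-at^i\sigma(\gamma))\in1+tJA[t]$ if $b=c$.

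(ii) By (i), $\det$ descends to a homomorphism on the matrices over $(R/JR)[t]/t^j$ with constant term $1$, compatibly with increasing $\nu$. It is invariant under conjugation by $h\in\GL_\nu(R/JR)$, because $\diag(h,h^{-1})$ is a product of elementary matrices and so lifts to $\GL_{2\nu}(R)$. Hence $M\mapsto\det(M(0)^{-1}M)$ is a homomorphism from the stable general linear group to an abelian group. It therefore factors through $K_1$.
\end{proof}

We need the following case of the trace formula. Here $F$ is the geometric Frobenius of $k$.

\begin{theorem}[Witte {\cite[Thm.~1.1]{witte}}]\label{witte}
Let $\Omega$ be an $\BF[[x]]$-algebra, not necessarily commutative, that is finite as a module. Let $\CG$ be a finite free right $\Omega$-module with a continuous $\Omega$-linear action of $\pi_1(U)$. Then $R\Gamma_c(\overline U,\CG)$ is a perfect complex, and in $K_1(\Omega[t]/t^j)$, for every $j$,
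\[
\prod_{v\notin\Sigma}\bigl[1-t^{\deg v}F_v\mid\CG\bigr]=\bigl[1-tF\mid R\Gamma_c(\overline U,\CG)\bigr].
\]
\end{theorem}

\subsection{Lifting the $L$-function}

Cohomology with coefficients in a finite extension of $\BF((x))$ is defined from the finite quotients of a stable lattice, as in the $\ell$-adic case. We extend it by direct limits to $\BE$-coefficients and to unions of finite-dimensional representations. Modules are left modules unless we say otherwise.

\begin{proof}[Proof of Proposition~\ref{lift}]
\emph{Step 1: a projective module.}
Let $R_0\subset R$ be the $W$-span of $\sigma(\Gamma_0)$. It is a finite $W$-algebra, and $\Gamma_0$ maps continuously to a finite subgroup of $(R_0/\ell)^*$. For an $R_0/\ell$-module $N$, put
\[
H^1_c(N)=H^1_c(\overline U,V\otimes_\BE N).
\]
By Lemma~\ref{noinv}, the groups $H^0$, $H^0_c$ and $H^2_c$ of $V\otimes_\BE N$ vanish. So $N\mapsto H^1_c(N)$ is exact. It commutes with direct sums, and is therefore given by tensoring with the right module $H^1_c(R_0/\ell)$. This module is finite and flat, hence projective. Its dual lifts to a finite projective $R_0$-module $P_0$, since $R_0$ is $\ell$-adically complete. Thus, naturally in $N$,
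\[
H^1_c(N)=\Hom_{R_0}(P_0,N).
\]

\emph{Step 2: the boundary.}
Choose an inertia group $I_y\subset\Gamma_0$ at each geometric point $y$ above $\Sigma$. For any $R_0$-module $N$, put
\[
\partial(N)=\bigoplus_yW^n\otimes_WN^{I_y}.
\]
This functor is represented by $C_0=\bigoplus_y(R_0/\mathfrak a_y)^n$, where $\mathfrak a_y$ is the left ideal generated by $\sigma(I_y)-1$. If $\ell N=0$, then $\partial(N)=\bigoplus_y(V\otimes_\BE N)^{I_y}$, because $\rho$ is unramified. The boundary map $\partial(N)\to H^1_c(N)$ is then injective, because $H^0$ vanishes. By Yoneda's lemma it comes from a surjection $P_0\to C_0/\ell$. Lift this to a map $P_0\to C_0$, which is surjective by Nakayama's lemma. Applying $R\otimes_{R_0}(-)$, we obtain a surjection of $R$-modules
\[
\theta:P\to C,
\]
with $P$ finite projective. Here $C$ represents $\partial$ on $R$-modules, and $P/\ell$ represents $H^1_c$ on $R/\ell$-modules.

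\smallskip
\emph{Step 3: lifting Frobenius.}
If $N$ is an $R/\ell$-module, then all of $\Gamma$ acts on $V\otimes_\BE N$. So $F$ acts on $H^1_c(N)$, naturally in $N$, and this action is given by an endomorphism $\overline\Phi$ of $P/\ell$.

The action preserves $\partial(N)$. It maps the summand at $y$ to the summand at the next point $y'$ of the Frobenius orbit by $\rho(\gamma_y)\otimes\sigma(\gamma_y)$. Here $\gamma_y\in\Gamma$ is a fixed element of degree one with $\gamma_yI_y\gamma_y^{-1}=I_{y'}$, and the product of the $\gamma_y$ around the orbit above $v$ is a Frobenius element at $v$. Lift the matrices $\rho(\gamma_y)$ to $\GL_n(W)$ in such a way that their product around this orbit has eigenvalues $a_{v,1},\dots,a_{v,n}$. (Lift a triangular form of $\rho(F_v)$, and adjust the last factor.) The same formula now defines an endomorphism of $\partial(N)$ for every $R$-module $N$, and hence an endomorphism $\Phi_C$ of $C$.

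Let $\Phi'$ be any lift of $\overline\Phi$ to $P$. Then $\theta\Phi'-\Phi_C\theta$ maps $P$ into $\ell C=\theta(\ell P)$. As $P$ is projective, we can correct $\Phi'$ by a map $P\to\ell P$ to get a lift $\Phi$ of $\overline\Phi$ with
\[
\theta\Phi=\Phi_C\theta .
\]
Write $P=R^\nu\varepsilon$ for an idempotent matrix $\varepsilon$, so that $\Phi$ is right multiplication by some $M\in\varepsilon M_\nu(R)\varepsilon$. Then $\Hom_R(P,N)=\varepsilon N^\nu$, and $\Phi$ acts on it by $M$. With $u$ as in Lemma~\ref{traces}, we define
\[
\CL=u\det(1-tM).
\]
By Lemma~\ref{dets}(i), $\det(1-tM)\in A[t]$. Hence $\CL\in(W\otimes\BT)[t]$.

\smallskip
\emph{Step 4: proof of (ii).}
We have $s(\CL)=s(u)\det\bigl(1-t\Phi\mid\Hom_R(P,\sigma_s)\bigr)$. Through $\theta$, the space $\partial(\sigma_s)$ is a $\Phi$-stable subspace of $\Hom_R(P,\sigma_s)$, and by construction
\[
\det\bigl(1-t\Phi\mid\partial(\sigma_s)\bigr)=\prod_{v\in\Sigma}\prod_iL_v(\sigma_s,a_{v,i}t^{\deg v})^{-1}.
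\]
So the product in (ii) is a polynomial, of degree at most the codimension of this subspace.

As an $R_0$-module, $\sigma_s$ is $\bigoplus\sigma_j$. It has a lattice over a finite extension of $W$, with reduction $\overline\sigma$ over $\BE$. Since $P_0$ is projective, $\Hom_R(P,\sigma_s)=\Hom_{R_0}(P_0,\sigma_s)$ has the same dimension as $H^1_c(\overline\sigma)$. Now $\rho$ is unramified, and Swan conductors are preserved by reduction. The Grothendieck--Ogg--Shafarevich formula \cite{raynaud} therefore gives
\[
\dim H^1_c(\overline\sigma)=n\Bigl(r(2g-2)+\sum_{v\in\Sigma}\bigl(r+\textstyle\sum_j\Sw_v(\sigma_j)\bigr)\deg v\Bigr).
\]
Subtracting $\dim\partial(\sigma_s)=n\sum_{v\in\Sigma}\dim\sigma_s^{I_v}\deg v$ proves (ii).

\smallskip
\emph{Step 5: proof of (i).}
Let $J\ni\ell$ be an ideal of finite index in $\BT'$. Then $\Lambda/J\Lambda$ is finite, and $\pi_1(U)$ acts on it continuously by left multiplication through $\sigma$. Apply Theorem~\ref{witte} to
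\[
\Omega=\BF[[x]]\otimes_{\BF_\ell}\Lambda/J\Lambda,\qquad\CG=\rho\otimes_{\BF_\ell}\Lambda/J\Lambda,
\]
and extend scalars from $\BF[[x]]$ to $\BE$. The ring $\Omega$ becomes $R/JR$. The complex becomes the projective right module $H^1_c(R/JR)=\varepsilon(R/JR)^\nu$ in degree one, with $F$ acting by $M$. Hence
\[
[1-tM]=\prod_{v\notin\Sigma}\bigl[1-t^{\deg v}\rho(F_v)\otimes\sigma(F_v)\bigr]^{-1}
\quad\text{in }K_1\bigl((R/JR)[t]/t^j\bigr).
\]
Lift each $\rho(F_v)$ to a matrix over $W$ with eigenvalues $a_{v,i}$, and apply $\delta$. We find that $\det(1-tM)$ agrees with the Euler product in (i) modulo $JA$ and $t^j$.

The ideals of finite index in the finitely generated $\BF_\ell$-algebra $\BT'/\ell$ have zero intersection, so $\bigcap_JJA=\ell A$. The congruence therefore holds modulo $\ell A[[t]]$. Multiplying it by $u$ gives (i), since $uA\subset W\otimes\BT$ and $u\in1+\ell\BT$.
\end{proof}

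\section{Automorphic methods}\label{automorphic}

We keep Assumption~\ref{ass}. In Section~\ref{averaging} we define the operators $H_d$ and state the vanishing theorem. Section~\ref{forms} recalls the facts about automorphic forms that we need, and Section~\ref{proofvan} proves the theorem. Section~\ref{rank}, which does not depend on the theorem, limits how much vanishing is possible.

\subsection{Averaging operators}\label{averaging}

Let $r\ge1$, and let $D=\sum m_vv$ be an effective divisor, possibly zero. Let $\CY_{r,D}$ be the set of isomorphism classes of pairs $(\CQ,\beta)$, where $\CQ$ is a vector bundle of rank $r$ on $X$ and $\beta\in\Hom(\CQ,\CO_D)$ is arbitrary. For a function $f$ on $\CY_{r,D}$ and a place $v$, put
\[
(Z_v(t)f)(\CQ,\beta)=\sum_{\CQ'}t^{\length(\CQ/\CQ')}f(\CQ',\beta|_{\CQ'}),
\]
where $\CQ'$ runs over the subsheaves with $\CQ/\CQ'$ supported at $v$. Operators at different places commute, and products over $i$ are taken in increasing order. On $\BE$-valued functions we define
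\[
\sum_{d\geq0}H_dt^d=\prod_v\prod_{i=1}^nZ_v(\alpha_{v,i}t^{\deg v}).
\]
Expanding the product gives
\begin{equation}\label{Hd}
(H_df)(\CQ,\beta)=\sum_{\CQ'}\lambda(\CQ/\CQ')\,f(\CQ',\beta|_{\CQ'}),
\end{equation}
a finite sum over the subsheaves for which $\CQ/\CQ'$ is torsion of degree $d$. The weight of a torsion sheaf $\CT=\bigoplus_v\CT_v$ is
\[
\lambda(\CT)=\prod_v\ \sum_{\CT_v=\CT^0\supset\dots\supset\CT^n=0}\ \prod_i\alpha_{v,i}^{\length(\CT^{i-1}/\CT^i)}.
\]
It does not depend on $r$ or $D$, and it satisfies
\begin{equation}\label{euler}
\sum_{j\ge0}\lambda(\CO_{jv})t^j=\prod_{i=1}^n(1-\alpha_{v,i}t)^{-1}.
\end{equation}

\begin{theorem}\label{vanishing}
If $d>n(r(2g-2)+\deg D)$, then $H_d=0$ on the $\BE$-valued functions on $\CY_{r,D}$.
\end{theorem}

\subsection{Automorphic forms over function fields}\label{forms}

Let $G=\GL_r$, let $\BA$ be the adeles of $K$, and let $\widehat\CO=\prod_v\CO_v$. Let $\CK\subset G(\widehat\CO)$ be the principal congruence subgroup of level $D$, and let $\Sigma$ be the support of $D$. By the \emph{Hecke algebra} we mean the complex Hecke algebra of $(G(\BA),\CK)$.

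Take $h\in G(\BA)$ and a row vector $y\in H^0(X,\CO_D)^r$. They define the bundle with generic fibre $K^r$ and completed stalks $h_v\CO_v^r$, together with the map $\beta=yh^{-1}$. In this way a function on $\CY_{r,D}$ becomes a tuple $(f_y)$ of functions on $G(K)\backslash G(\BA)/\CK$. If $G(\CO_v)$ has volume one, then
\[
(Z_v(t)f)_y(h)=\int_{M_r(\CO_v)\cap G(K_v)}t^{v(\det\mu)}f_{y\mu}(h\mu)\,d\mu .
\]
So $Z_v(t)$ is given by a matrix of power series over the Hecke algebra, whose $(y,y')$-entry is the integral over the $\mu$ with $y\mu=y'$. For $v\notin\Sigma$ this matrix is scalar.

By Harder's theorem \cite[Thm.~1.2.1]{harder}, cusp forms of a fixed level are supported on a fixed set that is compact modulo the centre. So, up to twists by $z^{\deg\det}$, there are only finitely many tuples $(\tau_1,\dots,\tau_m)$ of cuspidal automorphic representations of groups $\GL_{r_j}(\BA)$, with $\sum r_j=r$, that have nonzero vectors of level $D$. Choose representatives whose central characters have finite order.

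Lafforgue \cite[Th.~VI.9, Cor.~VII.5]{lafforgue} attaches to each $\tau_j$ a continuous $r_j$-dimensional $\ell$-adic representation $\sigma_j$ of $\pi_1(X\setminus\Sigma)$, with the same local $L$-factors and conductor exponents as $\tau_j$ at all places. (These factors have algebraic coefficients, so only the embedding of $\overline\BQ$ in $\BC$ matters.) We apply Section~\ref{families} to the resulting tuples $(\sigma_1,\dots,\sigma_m)$. To a specialization $s$ we attach the normalized parabolic induction
\[
\Pi_s=\Ind\Bigl(\bigotimes_j\tau_j\cdot(q^{(1-r)/2}z_j)^{\deg\det}\Bigr).
\]

The next lemma is a standard part of the spectral decomposition \cite{mw}. We recall the argument.

\begin{lemma}\label{separate}
An element of the Hecke algebra that kills every $\Pi_s^\CK$ kills every function on $G(K)\backslash G(\BA)/\CK$.
\end{lemma}

\begin{proof}
For a standard parabolic subgroup $P=MN$ with $m$ blocks, let $\CA_P$ be the space of finitely supported functions on $N(\BA)M(K)\backslash G(\BA)/\CK$ that are cuspidal along $M$. Mellin transform along the centre of $M$ embeds $\CA_P$ equivariantly in a product of spaces $\Pi_s^\CK$. So our element kills $\CA_P$, and hence also the series $\sum_{\gamma\in P(K)\backslash G(K)}\phi(\gamma h)$ for $\phi\in\CA_P$.

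These series span the finitely supported functions. Indeed, let $f$ be any nonzero function, and choose $P$ minimal such that the constant term $f_P$ is nonzero. Then $f_P$ is cuspidal along $M$. By Harder's theorem it has finite support on each fibre of the degree map to $\BZ^m$. It is therefore not orthogonal to $\CA_P$, and so $f$ is not orthogonal to all the series.

Finally, each value of a Hecke translate of a function involves only finitely many values of that function.
\end{proof}

\begin{lemma}\label{local}
On $\Pi_s^\CK$, every entry of the matrix $Z_v(t)/L_v(\sigma_s,t)$ is a polynomial in $t$ of degree at most $m_v-c_v(\sigma_s)$. In particular, $Z_v(t)$ acts as $L_v(\sigma_s,t)$ for $v\notin\Sigma$.
\end{lemma}

\begin{proof}
For a Schwartz function $\varphi$ on $M_r(K_v)$ and a matrix coefficient $\kappa$ of $\Pi_{s,v}$, put
\[
Z(\varphi,\kappa,t)=\int_{G(K_v)}\varphi(\mu)\kappa(\mu)t^{v(\det\mu)}d\mu .
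\]
We use the theorem of Godement and Jacquet, which holds for induced representations, with local factors equal to the products of those of the inducing data \cite[Thms.~3.3, 3.4]{gj}, \cite[\S2]{jacquet}. In our normalization it says that $Z(\varphi,\kappa,t)/L_v(\sigma_s,t)$ is a Laurent polynomial, and that
\begin{equation}\label{fe}
\frac{Z(\varphi,\kappa,t)}{L_v(\sigma_s,t)}=\mathrm{const}\cdot t^{-c_v(\sigma_s)}\,
\frac{Z(\widehat\varphi,\check\kappa,q_v^{-r}t^{-1})}{L_v(\sigma_s^\vee,q_v^{-1}t^{-1})}.
\end{equation}
Here $\check\kappa(\mu)=\kappa(\mu^{-1})$, and the Fourier transform is taken for the trace form and an additive character of conductor $\CO_v$.

The matrix coefficients of the $(y,y')$-entry of $Z_v(t)$ are such integrals, with $\varphi$ the characteristic function of $\{\mu\in M_r(\CO_v):y\mu=y'\}$. They are power series, so the left side of \eqref{fe} is a polynomial. Choose $w\in G(\CO_v)$ such that $yw$ is, at $v$, a multiple of the first basis vector. Put $\Delta=w\diag(\varpi^{m_v},1,\dots,1)$, with $\varpi$ a uniformizer. Then $\varphi$ is invariant under translation by $\Delta M_r(\CO_v)$. So $\widehat\varphi$ is supported on $M_r(\CO_v)\Delta^{-1}$, where $v(\det)\ge-m_v$. The right side of \eqref{fe} therefore lies in $t^{m_v-c_v(\sigma_s)}\BC[[t^{-1}]]$, which gives the bound.

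For $v\notin\Sigma$ the bound is $0$, and the constant term of $Z_v(t)$ is the identity.
\end{proof}

\subsection{Proof of the vanishing theorem}\label{proofvan}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
For $v\notin\Sigma$, let $T_{v,i}$ be the usual Hecke operator, which sums over the $\CQ'$ with $\CQ/\CQ'\cong\CO_X/\mathfrak m_v\oplus\dots\oplus\CO_X/\mathfrak m_v$ ($i$ summands). These operators commute, $T_{v,r}$ permutes $\CY_{r,D}$, and Tamagawa's identity \cite{tamagawa} reads
\[
Z_v(t)^{-1}=\sum_{i=0}^r(-1)^iq_v^{i(i-1)/2}T_{v,i}t^i .
\]
By Lemma~\ref{local}, this polynomial acts on $\Pi_s^\CK$ as $s(\det(1-t\sigma(F_v)))$. By Lemma~\ref{separate}, every relation among the generators of $\BT$ therefore holds among the corresponding operators. So $\BT$ acts on functions on $\CY_{r,D}$, by matrices over $\BZ_\ell$ with finitely many nonzero entries in each row. In this action $\det(1-t\sigma(F_v))^{-1}$ acts as $Z_v(t)$.

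With $\CL$ as in Proposition~\ref{lift}, consider the operator
\[
\widetilde H(t)=\CL(t)\prod_{v\in\Sigma}\prod_{i=1}^nZ_v(a_{v,i}t^{\deg v})
\]
on $W$-valued functions. By Proposition~\ref{lift}(i), its reduction modulo $\ell$ is $\sum H_dt^d$. So it suffices to bound the degree of $\widetilde H(t)$, and we may do this over $\BC$.

On $\Pi_s^\CK$, the matrix of $\widetilde H(t)$ is the product of the polynomial in Proposition~\ref{lift}(ii) and of the matrices
\[
Z_v(a_{v,i}t^{\deg v})/L_v(\sigma_s,a_{v,i}t^{\deg v}),\qquad v\in\Sigma,\quad1\le i\le n.
\]
By that proposition and Lemma~\ref{local}, its entries are polynomials of degree at most
\[
n\Bigl(r(2g-2)+\sum_{v\in\Sigma}c_v(\sigma_s)\deg v\Bigr)+n\sum_{v\in\Sigma}\bigl(m_v-c_v(\sigma_s)\bigr)\deg v,
\]
which equals $n(r(2g-2)+\deg D)$. By Lemma~\ref{separate}, the same bound holds on all functions.
\end{proof}

\subsection{Raising the rank}\label{rank}

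In the following proposition, $\lambda$ may be any $\BE$-valued function on the isomorphism classes of torsion sheaves of degree $d$. The operator $H_d$ is defined from it by \eqref{Hd}.

\begin{prop}\label{raising}
Let $b<d$ be an integer. Suppose that $H_d=0$ on $\CY_{r,D}$ whenever $r\le n$ and $r(2g-2)+\deg D\le b$. If $\lambda(\CO_{D_0})\neq0$ for some effective divisor $D_0$ of degree $d$, then
\[
(n+1)b\le d+(n+1)^2(g-1).
\]
\end{prop}

\begin{proof}
Let $\omega$ be the canonical bundle. On a bundle $\CQ$ of rank $r$ we consider three kinds of data:
\[
\beta\in\Hom(\CQ,\CO_D),\qquad\xi\in\Ext^1(\CQ,\omega^r),\qquad e\in\Hom(\omega^{r-1},\CQ).
\]
Formula \eqref{Hd} defines $H_d$ on functions of isomorphism classes of pairs of each kind. For $\xi$ we use pullback to $\CQ'$. For $e$ we sum only over the $\CQ'$ that contain the image of $e$. Call a pair \emph{visible} if $H_df$ is nonzero at it for some $f$. Call a bundle \emph{positive} if it has no nonzero map to a line bundle of degree at most $b$.

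We claim that for $1\le r\le n+1$ there is a visible pair $(\CQ,e)$ with $\CQ$ positive of rank $r$ and degree $d+r(r-1)(g-1)$. For $r=1$ take $\CO_X(D_0)$ with its canonical section. The sum \eqref{Hd} then has the single term $\CQ'=\CO_X$, of weight $\lambda(\CO_{D_0})\neq0$. Now suppose that $(\CQ,e)$ has been found in rank $r\le n$.

\smallskip
\emph{Some pair $(\CQ,\xi)$ is visible.} By Serre duality, $\Ext^1(\CQ',\omega^r)$ is dual to $\Hom(\omega^{r-1},\CQ')$, naturally in $\CQ'$. Fix a nontrivial character $\psi:k\to\BE^*$, and put $\widehat f(\CQ',\xi')=\sum_{e'}\psi(\langle e',\xi'\rangle)f(\CQ',e')$. Interchanging the two sums gives
\[
(H_d\widehat f)(\CQ,\xi)=\sum_{e'\in\Hom(\omega^{r-1},\CQ)}\psi(\langle e',\xi\rangle)\,(H_df)(\CQ,e').
\]
The Fourier transform is invertible because $\ell\neq p$. So for suitable $f$ the left side is nonzero for some $\xi$. Let
\[
0\longrightarrow\omega^r\stackrel{e^+}\longrightarrow\CM\longrightarrow\CQ\longrightarrow0
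\]
be the extension with this class.

\smallskip
\emph{The pair $(\CM,e^+)$ is visible.} The subsheaves $\CM'\subset\CM$ that contain $\omega^r$ correspond to the subsheaves $\CQ'\subset\CQ$, and $\CM/\CM'=\CQ/\CQ'$. The isomorphism class of $(\CM',e^+)$ determines that of $(\CQ',\xi|_{\CQ'})$. Hence any value $(H_df)(\CQ,\xi)$ is also a value $(H_df^+)(\CM,e^+)$, for a suitable function $f^+$.

\smallskip
\emph{The bundle $\CM$ is positive.} Suppose there is a nonzero map $\CM\to\CN$ to a line bundle of degree at most $b$. It is nonzero on $\omega^r$, because $\CQ$ is positive. So we get an exact sequence
\[
0\longrightarrow\omega^r\longrightarrow\CN\longrightarrow\CO_D\longrightarrow0
\]
with $r(2g-2)+\deg D\le b$. If $\zeta$ is its class, then $\xi=\beta^*\zeta$ for the induced map $\beta:\CQ\to\CO_D$. For any $f$, put $f^\flat(\CQ',\beta')=f(\CQ',\beta'^*\zeta)$. Then $(H_df)(\CQ,\xi)=(H_df^\flat)(\CQ,\beta)$, which is zero by hypothesis. This contradicts the visibility of $(\CQ,\xi)$.

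\smallskip
Since $\deg\CM=\deg\CQ+r(2g-2)$, the claim follows by induction. Take $\CQ$ as in the claim with $r=n+1$, and a line bundle $\CN$ of degree $b$, which exists because $k$ is finite. As $\Hom(\CQ,\CN)=0$, Riemann--Roch gives
\[
0\ge\chi(\CQ^\vee\otimes\CN)=rb-\deg\CQ-r(g-1)=rb-d-r^2(g-1).\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
We first show that Assumption~\ref{ass} cannot hold. For $d\ge1$ put $b=\lfloor(d-1)/n\rfloor$. Then $d>nb$, so Theorem~\ref{vanishing} supplies the vanishing required in Proposition~\ref{raising}. The inequality in that proposition fails for large $d$. Hence $\lambda(\CO_{D_0})=0$ for every effective divisor $D_0$ of large degree. Then the series \eqref{euler} is a polynomial, which is absurd because the $\alpha_{v,i}$ are nonzero.

Now let $X$ and $\rho$ be arbitrary. We may replace $X$ by a connected finite \'etale cover, and $k$ by its field of constants. So assume $\rho\equiv1\pmod x$, which makes the image a pro-$\ell$ group. For $v\in S$, the group $\rho(I_v)$ is then topologically generated by one element $\gamma$, which is conjugate to $\gamma^{q_v}$. The eigenvalues of $\gamma$ are thus roots of unity, and a power of $\gamma$ is unipotent. In characteristic $\ell$ this forces $\gamma$ to have finite order. Choose $j$ such that the finite groups $\rho(I_v)$, $v\in S$, inject into $\GL_n(\BF[x]/x^j)$. On the cover that trivializes $\rho$ modulo $x^j$, the representation is everywhere unramified. We may therefore assume that $X$ is projective.

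Each composition factor of $\BF((x))^n$ has a stable lattice, so by the first paragraph it has finite geometric monodromy. After a further cover, $\rho(\pi_1(\overline X))$ consists of unipotent upper triangular matrices in a suitable basis. It is then nilpotent and of finite exponent. It is also topologically finitely generated, being a pro-$\ell$ quotient of $\pi_1(\overline X)$. Hence it is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rings}]
The ring $R_X^\eta$ is complete, local and Noetherian, and it is topologically generated over $\CO$ by the traces of the universal deformation \cite{mazur}, \cite{carayol}. Suppose it is not finite over $\BZ_\ell$. Then it has a one-dimensional quotient that is a domain of characteristic $\ell$. The normalization of this quotient is $\BF'[[x]]$ for a finite field $\BF'$.

By Theorem~\ref{main}, the resulting representation $\rho$ over $\BF'[[x]]$ has finite geometric monodromy. Let $\gamma\in\pi_1(X)$ lift the Frobenius of $k$. Some power of $\rho(\gamma)$ centralizes the finite group $\rho(\pi_1(\overline X))$, and hence the whole image. This power is scalar by absolute irreducibility, and it has finite order because $\det\rho$ does. So $\rho$ has finite image. Its traces are then algebraic over $\BF_\ell$ and lie in $\BF'$. Thus the image of $R_X^\eta$ lies in $\BF'$, a contradiction.

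For the second assertion, put $h^i=\dim H^i(\pi_1(X),\mathrm{ad}^0\rhobar)$. The cocycles with values in $\mathrm{ad}^0\rhobar$ form a space of dimension $h^1+n^2-1-h^0$, and the coboundaries of $\mathrm{ad}\,\rhobar$ form a subspace of dimension $n^2-1$. By obstruction theory \cite{mazur}, $R_X^\eta$ is therefore the quotient of a power series ring over $\CO$ in $h^1-h^0$ variables by at most $h^2$ relations. If $S\neq\emptyset$, then $\pi_1(\overline X)$ has $\ell$-cohomological dimension at most one, and the Hochschild--Serre spectral sequence gives $h^2=h^1-h^0$. Since $R_X^\eta/\ell$ is finite, the relations together with $\ell$ form a system of parameters of the power series ring, and hence a regular sequence. So $R_X^\eta$ is flat over $\BZ_\ell$ and a complete intersection.
\end{proof}

Corollary~\ref{corBK} follows from the two theorems, because its hypothesis implies that $S\neq\emptyset$ and that $\rhobar$ is absolutely irreducible.

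\end{document}
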